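\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Formation of crests for 2d water waves]{Finite time formation of crests from analytic data for 2d gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the two dimensional gravity water wave equation can break down in finite time without self-intersection. The flow is irrotational and infinitely deep, and there is no surface tension and no forcing. The data are real analytic and have finite energy. The velocity stays bounded and the interface stays uniformly chord-arc, while the curvature blows up at one point in an asymptotically self-similar way. The final interface has a crest whose two sides are asymptotic to rays or to slowly winding logarithmic spirals, with an opening as close to $120^\circ$ as we please.
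\end{abstract}

\maketitle

\section{Introduction}

Let an ideal fluid of density $1$ fill a plane domain $\Omega(t)$ of infinite depth, lying under a free interface $\Sigma(t)$. With unit gravity $-\mathbf k$ and no surface tension, an irrotational motion is governed by
\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\mathbf k-\nabla P,\quad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\
P=0\text{ on }\Sigma(t),\quad \Sigma(t)\text{ moves with the fluid.}
\end{cases}
\end{equation}
Wu \cite{wu97} proved that the Taylor sign condition always holds for smooth solutions of \eqref{euler}, and that the problem is locally wellposed in Sobolev spaces. Small localized data give global solutions \cite{wu09,ip,ad}. Kinsey and Wu \cite{kw} found an energy $\mathfrak E$ that is finite for some interfaces with angled crests. Wu \cite{wu15,wu19} solved the Cauchy problem in this class, and showed that a smooth solution can be continued until the interface touches itself or $\mathfrak E$ becomes unbounded. See \cite{iptt} for a pointwise continuation criterion.

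The first alternative occurs: these are the splash and splat singularities of \cite{ccfgg,cs}, in which the parametrized interface remains smooth. The question is whether the second alternative occurs by itself, that is, whether a smooth wave can form a crest. Liu and Pego \cite{lp} survey this problem of local singularities, and give numerical evidence for unstable self-similar corner formation. A singularity shaped like a logarithmic spiral was proposed in \cite{fh}.

The rigorous results that we know concern other situations. Crests present in the data are rigid in the class $\mathfrak E<\infty$ \cite{ag1}, and some solutions that start with corners or cusps break down \cite{ag2,ceg}. The self-similar waves of \cite{wu12} have corners at all times. The explicit singular flows of \cite{lh,zk} have infinite energy, and they either blow up everywhere or have negative pressure; see \cite{lp}. The papers \cite{cww,ly} treat the collapse of cavities. Very recently, self-similar formation of corners with angle near $\pi$ was proved in \cite{ccg} for capillary waves, in fluid domains that are wedges at infinity; that motion is driven by surface tension.

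In this paper we show that the second alternative occurs for \eqref{euler}, with analytic data of finite energy. We start from the Stokes corner flow. We round off its vertex with a small copy of the almost-highest wave of Longuet-Higgins and Fox \cite{lf}, and let the rounded part shrink. The almost-highest wave approaches the corner with an oscillating tail. For a discrete set of sizes this tail matches an analytic solution of the outer problem, and we obtain an exact analytic self-similar solution. We then show that a finite energy solution of \eqref{euler} converges to it in self-similar variables.

Matching an oscillating tail is a known way to find self-similar solutions of the supercritical heat equation, see \cite{crs}. Passing from a profile to finite energy data by adjusting finitely many parameters is the strategy of \cite{crs,mrrs}. Here the profile equation is nonlocal, and two nondegeneracy facts are needed that do not follow from ODE theory. The first is that the tail really oscillates, as predicted in \cite{lf,mc} (Proposition~\ref{inner}). The second is that every nontrivial analytic solution of the outer problem oscillates (Proposition~\ref{outer}). We work with functions that are holomorphic slightly beyond the interface, and this avoids any loss of derivatives.

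Section~\ref{prelim} contains the notation, the form of the equation that we use, and the results on steady waves that we quote. The main results are stated in section~\ref{main} and proved in sections~\ref{proof1} and~\ref{proof2}. Three analytic lemmas are in Appendix~\ref{ineq}, and some identities are in Appendix~\ref{iden}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and convention}
$P_-$ is the lower half plane. The Riemann mapping variable is $x\in\C$, a prime means $\partial_x$, $f^*(x):=\overline{f(\bar x)}$ and $\jap x:=1+|x|$. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$. Let
$$\zeta:=(ix)^{1/3},$$
with the principal branch, and let $\sigma$ be the real cube root of $x\in\R$, continued analytically near $\R\setminus\{0\}$. Then $\zeta=e^{\pm i\pi/6}|\sigma|$ for $\pm x>0$, and $3x\partial_x=\zeta\partial_\zeta$. For $0\le\ep\le1$ and a small aperture $\delta>0$ let
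\begin{gather*}
D_\ep:=\{\Im x<\delta(\ep+|\Re x|)\},\qquad S_\ep:=\{|\Im x|<\delta(\ep+|\Re x|)\},\\
\rho:=\ep+|x|.
\end{gather*}
Unless $\delta$ has been fixed, we decrease it freely and use Cauchy's estimates to differentiate bounds for holomorphic functions. For $x\in P_-$ let
$$\PP f(x):=\frac1{2\pi i}\int_\R\Big(\frac1{x-y}+\frac y{1+y^2}\Big)f(y)\,dy.$$
If $f$ is real, then $\Re\PP f=f/2$ on $\R$. The estimates for $\PP$ are in Lemma~\ref{lemP}.

We often use this form of Liouville's theorem: a function holomorphic in $D_0$, real on $\R\setminus\{0\}$, and $O(|x|^{-s}+|x|^s)$ for some $0<s<1$, is constant.

Let
$$\Delta_e(p):=p\cos\frac{\pi p}6-\sqrt3\sin\frac{\pi p}6,\qquad \Delta_o(p):=p\sin\frac{\pi p}6+\sqrt3\cos\frac{\pi p}6 .$$
By Lemma~\ref{roots}, in $|\Re p|\le5$ the zeros of $\Delta_e$ are $0,\pm1$, and those of $\Delta_o$ are $\pm ip_0$ for some $p_0>0$. All of them are simple. For $a\in\C$ let
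$$J_a:=a\,\zeta^{-2+ip_0}+\bar a\,\zeta^{-2-ip_0}.$$

\subsection{The equation in the Riemann mapping variable}\label{equation}
Let $Z(\cdot,t):P_-\to\Omega(t)$ be conformal, with $Z'\to1$ at infinity. It is determined up to a real translation of $x$, which may depend on $t$. As in \cite{wu15}, $Z_t=(\partial_t+b\partial_x)Z$ and $Z_{tt}=(\partial_t+b\partial_x)^2Z$ are the velocity and the acceleration on the interface, where $b$ is real. On all other functions, a subscript $t$ is a partial derivative. For non-self-intersecting interfaces, \eqref{euler} is equivalent to
\begin{equation}\label{ww}
Z_{tt}+i=i\mathcal AZ'\quad\text{on }\R,\qquad \mathcal A\text{ real},
\end{equation}
with $\bar Z_t$, $Z'-1$, $1/Z'-1$ holomorphic in $P_-$ and zero at infinity; see \cite[\S2]{wu15}.

We use the form of this equation due to Dyachenko \cite{dy}, in a freely falling frame. The unknowns $R,F,U,K$ are holomorphic in $P_-$, $g\ge0$ is a constant, and
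\begin{equation}\label{dy}
\begin{gathered}
R_t+UR'-U'R=0,\qquad F_t+UF'+RK'+igR=0,\\
\Im U=\Im(F\bar R),\qquad \Re K=\tfrac12|F|^2\qquad\text{on }\R.
\end{gathered}
\end{equation}
Suppose $R\neq0$ on $\overline P_-$. By the first equation there is $Z$ with $Z'=1/R$ and $\partial_tZ=-U/R$. On $\R$ the functions $b:=U+\bar FR$ and $A:=-i(K'-\bar FF')$ are real, and
$$Z_t=\bar F,\qquad Z_{tt}=i(A+g)|R|^2Z'.$$
Suppose also that $R\to R_\infty\ne0$ and $F\to F_\infty(t)$ at infinity, with $\frac d{dt}F_\infty=-igR_\infty$. Then
\begin{equation}\label{frame}
\tilde Z:=R_\infty\Big(Z-\int\bar F_\infty\,dt\Big)
\end{equation}
satisfies \eqref{ww} with gravity $g|R_\infty|^2$ in place of $1$. If $g>0$, it satisfies \eqref{ww} in the reversed time variable $\sqrt g\,|R_\infty|(1-t)$.

The Stokes corner flow is the solution $R=3\zeta$, $F=\zeta-2it$ of \eqref{dy} with $g=0$.

\subsection{Nekrasov's equation}
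Let $G(x,y):=\log\big|\frac{x+y}{x-y}\big|$. We quote two classical results.

\begin{proposition}\label{known}
1. \textup{(\cite{kn,am}; see \cite[\S\S9--11]{to})} For a sequence $\ep\to0^+$ there are continuous functions $\theta_\ep:[0,\pi]\to[0,\pi/3]$, positive on $(0,\pi)$, with
$$\theta_\ep(s)=\frac1{3\pi}\int_0^\pi G\big(\tan\tfrac s2,\tan\tfrac y2\big)\frac{2\sin\theta_\ep(y)}{\ep+2\int_0^y\sin\theta_\ep}\,dy .$$

2. \textup{(\cite{aft})} If $\inf\theta>0$, $\sup\theta\le\pi/3$ and
$$\theta(x)=\frac1{3\pi}\int_0^\infty G(x,y)\frac{\sin\theta(y)}{\int_0^y\sin\theta}\,dy\qquad\text{for all }x>0,$$
then $\theta\equiv\pi/6$.
\end{proposition}

\section{The main results}\label{main}

\begin{theorem}[Analytic self-similar solutions]\label{th1}
For every $\eta>0$ there are $\gamma\in\R$ and $n\in\C$ with $|\gamma-3|+|n-1|<\eta$, and functions $r_*,q_*$ holomorphic in a neighborhood of $\overline P_-$, such that with $m:=\gamma-1-\bar n$,
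$$R=t^mr_*(x/t^\gamma),\qquad F=t^n\big(q_*(x/t^\gamma)-2i\big),\qquad t>0,$$
solves \eqref{dy} with $g=0$. Moreover $r_*\ne0$ on $\overline P_-$, and $r_*=c_*(ix)^{m/\gamma}+O(|x|^{1/5})$ at infinity, with $c_*\neq0$.
\end{theorem}

\begin{theorem}[Formation of a crest]\label{th2}
For every $\eta>0$ there are $0<T^*<\infty$, numbers $\beta\in\R$, $\nu\in\C$ with $|\beta-2|+|\nu-\frac23|<\eta$, and a solution of \eqref{euler} on $[0,T^*)$ with the following properties.

1. For $t<T^*$ the interface and the velocity are real analytic, the interface tends to the real axis at both ends, and the energy is finite. For every $s$, the functions $Z'-1$, $Z_t$, $Z_{tt}$ belong to $C([0,T^*),H^s(\R))$.

2. The velocity is bounded uniformly in $t$, and $Z(\cdot,t)$ converges locally uniformly to a limit $Z(\cdot,T^*)$ as $t\to T^*$. For all $0\le t\le T^*$ and real $x_1<x_2$,
\begin{equation}\label{ca}
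|Z(x_2,t)-Z(x_1,t)|\ge\frac13\int_{x_1}^{x_2}|Z'(x,t)|\,dx .
\end{equation}

3. As $t\to T^*$,
$$\|\nabla\mathbf v(t)\|_{L^\infty}\approx(T^*-t)^{-1},\qquad \max_{\Sigma(t)}|\mathrm{curvature}|\approx(T^*-t)^{-\beta}.$$

4. $Z(\cdot,T^*)$ is real analytic with nonzero derivative on $\R\setminus\{0\}$, and for some $c\ne0$,
$$Z(x,T^*)-Z(0,T^*)=c\,(ix)^\nu(1+o(1))\qquad\text{as }x\to0 .$$
\end{theorem}

\begin{remark}
1. A polynomial in $\mathfrak E$ bounds $\|\nabla\mathbf v\|_{L^\infty}$, see \cite[Appendix C]{wu15}. So $\mathfrak E(t)\to\infty$, and the blow-up alternative of \cite[Theorem 3.1]{wu15} takes place, with no self-intersection. By the scaling $\lambda Z(x/\lambda,t/\sqrt\lambda)$, the height and the energy of the wave can be made arbitrarily small.

2. If $\nu$ is real, the crest is a corner of interior angle $\pi\nu$. Otherwise its sides are asymptotic to two logarithmic spirals $\arg z=\frac{\Im\nu}{\Re\nu}\log|z|+\text{const}$, separated by the angle $\pi|\nu|^2/\Re\nu$. In both cases the interface is not $C^1$. We do not decide which case occurs. We also do not claim that the initial interface is a graph, or that the blow-up is stable.
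\end{remark}

\section{The proof of Theorem~\ref{th1}}\label{proof1}

\subsection{The almost-highest wave}

\begin{proposition}\label{inner}
There are $\delta>0$, $a_1\in\C\setminus\{0\}$, and $Q_1,K_1$ holomorphic in $D_1$, such that
\begin{gather}
3Q_1K_1'=2i,\quad |Q_1|\approx\jap x^{1/3}\ \text{ in }D_1,\qquad \Re K_1=\tfrac12|Q_1|^2\ \text{ on }\R,\label{steady}\\
Q_1=\zeta+J_{a_1}+O(|x|^{-11/12})\qquad\text{as }x\to\infty\text{ in }D_1.\label{tail}
\end{gather}
Moreover $|\arg Q_1|\le\pi/3$ on $\overline P_-$. On $\R$, the functions $|Q_1|$ and $\Re Q_1$ are even and nondecreasing in $|x|$.
\end{proposition}

\begin{proof}
We drop the subscript from $Q_1,K_1$.

\subsubsection*{Step 1. The equation on the half line}
This limit goes back to McLeod \cite{mc}. Let $\theta(x):=\theta_\ep(\ep x)$ and $W(x):=1+2\int_0^x\sin\theta$. Then
$$\theta(x)=\frac1{3\pi}\int_0^{\pi/\ep}G_\ep(x,y)\frac{W'(y)}{W(y)}\,dy,\qquad G_\ep(x,y):=G\big(\tan\tfrac{\ep x}2,\tan\tfrac{\ep y}2\big).$$
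We have $G_\ep\le G$, and $G_\ep\gtrsim G$ for $x,y\le\pi/(2\ep)$. Divide by $\theta(x)$ and integrate over $(0,X)$. Since $\sin\theta\ge\frac45\theta$ and $G_\ep$ is symmetric,
$$X\ge\frac8{15\pi W(X)}\iint_{(0,X)^2}G_\ep\,\frac{\theta(y)}{\theta(x)}\ge\frac8{15\pi W(X)}\iint_{(0,X)^2}G_\ep .$$
So $W'/W\lesssim1/\jap y$ uniformly in $\ep$, and the functions $\theta$ are locally equicontinuous. A subsequence converges to a solution of
\begin{equation}\label{half}
\theta(x)=\frac1{3\pi}\int_0^\infty G(x,y)\frac{W'(y)}{W(y)}\,dy,\qquad W=1+2\int_0^x\sin\theta,\qquad 0\le\theta\le\frac\pi3 .
\end{equation}
Because $\iint_{(0,1)^2}G=2\log2$ and $\frac{16\log2}{15\pi}>\frac15$, the limit satisfies
\begin{equation}\label{W}
x/5\le W(x)\le1+2x .
\end{equation}
For $x\ge1$ this gives $W(30x)\ge2W(x)$, hence $\theta(x)\ge c>0$ by \eqref{half}. The functions $\theta(\lambda\,\cdot)$, $\lambda\ge1$, are locally equicontinuous on $(0,\infty)$, and part 2 of Proposition~\ref{known} applies to any limit of them as $\lambda\to\infty$. Therefore $\theta\to\pi/6$ and $W/x\to1$ as $x\to\infty$.

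\subsubsection*{Step 2. The functions $Q$ and $K$}
Extend $W$ evenly and $\theta$ oddly, and let $Q:=\exp(\frac23\PP\log W)$. An integration by parts and \eqref{half} give $Q=W^{1/3}e^{i\theta}$ on $\R$. By the maximum principle, $|Q|\approx\jap x^{1/3}$ and $|\arg Q|\le\pi/3$ on $\overline P_-$. Since $W'=2\sin\theta$, a primitive $K$ of $2i/(3Q)$ satisfies $2\Re K=|Q|^2$ on $\R$.

We continue $K$ across $\R$ by Lewy's argument \cite{le}. On $\R$,
$$K'=\frac{2i\,Q^*}{3(K+K^*)}.$$
Regard this as an ODE for $K$, with coefficients $Q^*,K^*$ holomorphic in the upper half plane. For $x_0\in\R$ we have $(K+K^*)(x_0)\approx\jap{x_0}^{2/3}$, while $|Q^*|\approx\jap x^{1/3}$ and $|(K^*)'|\approx\jap x^{-1/3}$. Picard iteration therefore gives a solution in the closed upper half disc of radius $c\jap{x_0}$ about $x_0$, with $|K+K^*|\approx\jap{x_0}^{2/3}$. It agrees with $K$ on the diameter, by uniqueness. So $K$ and $Q=(K+K^*)/Q^*$ extend to some $D_1$, and \eqref{steady} holds.

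The function $2\Re K-|Q|^2$ is superharmonic in $P_-$, zero on $\R$ and $o(|x|)$. Hence it is nonnegative, and its normal derivative shows that $K'-\bar QQ'=iA$ on $\R$ with $A\ge0$. Multiplying by $Q$ and taking real parts, we get $|Q|^2\Re Q'=A\Im Q$. So $\Re Q$ is nondecreasing for $x>0$.

\subsubsection*{Step 3. The expansion at infinity}
Let $\Lambda:=\log(Q/\zeta)$. For $x>0$ we have $\Lambda=T/3+i\vartheta$, where $T:=\log(W/x)$ and $\vartheta:=\theta-\pi/6$. From $xT'=2e^{-T}\sin\theta-1$,
$$h:=xT'+T-\sqrt3\,\vartheta=O(|\Lambda|^2)\qquad\text{for }x\ge1,$$
and $h,\Lambda=O(|\log x|)$ as $x\to0$. Use the variable $s=\log x$, and write $z$ for $\partial_s$. The tempered function $\Lambda_0(s):=\Lambda(-ie^s)$ is real by symmetry, and $\Lambda(e^s)=e^{i\pi z/2}\Lambda_0$. So
$$h=\big(3(1+z)\cos\tfrac{\pi z}2-\sqrt3\sin\tfrac{\pi z}2\big)\Lambda_0=\Delta_o(3+3z)\Lambda_0 .$$
Thus $\Lambda=k_1*h$ in the variable $s$, where $k_1$ has the two-sided Laplace transform $e^{i\pi z/2}/\Delta_o(3+3z)$. In $-\frac83\le\Re z\le\frac12$ this function has only the simple poles $z_\pm=-1\pm ip_0/3$, and it belongs to $H^1$ on the vertical lines that avoid them. Hence $e^{-cs}k_1\in L^1$ for $-1<c\le\frac12$, and
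$$k_1=\sum_\pm\frac{e^{z_\pm(s+i\pi/2)}}{3\Delta_o'(\pm ip_0)}+k_2,\qquad e^{-cs}k_2\in L^1\ \text{ for }-\tfrac83\le c<-1 .$$
Let $\omega_N:=\min(e^{3s/4},N)$. Since $\omega_N(s)\le(1+e^{3(s-s')/4})\omega_N(s')$ and $h=o(|\Lambda|)$ at $+\infty$,
$$\sup\omega_N|\Lambda|\le C\sup\omega_N|h|\le C'+\tfrac12\sup\omega_N|\Lambda|$$
uniformly in $N$. So $\Lambda=O(x^{-3/4})$ and $h=O(x^{-3/2})$. As $h$ is real, the decomposition of $k_1$ gives $a_1\in\C$ with
$$\Lambda=J_{a_1}/\zeta+O(|x|^{-3/2})$$
for $x>0$, and by symmetry for $x<0$. This holds in $\overline P_-$ by the Phragm\'en--Lindel\"of theorem. Since $\Lambda$ is bounded at infinity in $D_1$, the two-constants theorem gives the same expansion with error $O(|x|^{-5/4})$ in $D_1$, after decreasing $\delta$. This proves \eqref{tail}.

\subsubsection*{Step 4. $a_1\ne0$}
Suppose $a_1=0$. Then $h=O(x^{-3})$ at infinity, and Step 3 gives $\Lambda=O(|x|^{-8/3})$ in $\overline P_-$. By Cauchy's theorem $\int_\R x^4\Lambda^2dx=0$. Its real part says that $\|\vartheta\|=\frac13\|T\|$, in the norm of $L^2((0,\infty),x^4dx)$. Now $W-x=x(e^T-1)$ vanishes at infinity, and $|(W-x)'|\le2|\vartheta|$. Hardy's inequality gives $\|e^T-1\|\le\frac43\|\vartheta\|$. By \eqref{W} we have $e^T\ge1/5$, so $|T|\le\frac54\log5\cdot|e^T-1|$. Altogether
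$$\|\vartheta\|\le\tfrac59\log5\cdot\|\vartheta\|\le0.9\,\|\vartheta\| .$$
So $\theta\equiv\pi/6$, which contradicts $\theta(0)=0$.
\end{proof}

For the rest of this section we fix $\delta$. We take it so small that Proposition~\ref{inner} holds with aperture $2\delta$, that $|\arg(Q_1Q_1^*)|\le\pi/6$ in $S_1$, and that $\Re\frac{\sigma^2}{1+\sigma+\sigma^2}>0$ on $\overline S_0\setminus\{0\}$. Let
$$Q_\ep(x):=\ep^{1/3}Q_1(x/\ep),\quad K_\ep(x):=\ep^{2/3}K_1(x/\ep),\qquad Q_0:=\zeta,\quad K_0:=\zeta^2 .$$

\subsection{The linearized steady equation}

\begin{lemma}\label{liouville}
Let $v=(v_1,v_2)$, $\dot u$, $\dot k$ be holomorphic in $D_\ep$ and satisfy
\begin{equation}\label{linsteady}
\begin{gathered}
\dot uQ_\ep'-\dot u'Q_\ep=0,\qquad \dot uQ_\ep'+v_1K_\ep'+3Q_\ep\dot k'=0,\\
\Im\dot u=\Im\big(\bar Q_\ep(3v_2-v_1)\big),\qquad \Re\dot k=\Re(\bar Q_\ep v_2)\qquad\text{on }\R\setminus\{0\}.
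\end{gathered}
\end{equation}

1. If $\ep>0$, $v=O(\jap x^{-1/2})$, $\dot u$ is bounded and $v_2(0)=0$, then $v=0$.

2. If $\ep=0$ and $v=O(|x|^{-1/2}+|x|^{2/5})$, then $v=(-6c_1\zeta,\ c_1\zeta+c_2)$ with $c_1\in\R$, $c_2\in\C$.
\end{lemma}

\begin{proof}
We drop the subscript $\ep$. The quadruples
$$(v_1,v_2,\dot u,\dot k)=(0,c_2,-3\bar c_2Q,\bar c_2Q)\qquad\text{and}\qquad c_1(-6Q,Q,0,2K)$$
solve \eqref{linsteady}. The first equation says that $\dot u/Q$ is constant, so by subtracting the first quadruple we make $\dot u=0$. Then $(3v_2-v_1)/Q$ is a real constant by Liouville's theorem, and by subtracting the second we make $v_1=3v_2$. In case 1, the decay forces $c_1=c_2=0$. It remains to show that $\omega:=v_2/Q$ vanishes.

We have $\dot k'=-\omega K'$, and $\Re\dot k=|Q|^2\Re\omega$ on $\R\setminus\{0\}$. Write $Q=W^{1/3}e^{i\theta}$ there. Differentiating and using $W'=2\sin\theta$, we find
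\begin{equation}\label{nek}
\xi'=\tfrac23\cos\theta\,\Im\omega,\qquad\text{where }\xi:=W\Re\omega .
\end{equation}

In case 1, $\omega(0)=0$ and $\omega=O(\jap x^{-5/6})$, so $\int_\R\omega^2\,dx/x=0$. We take the imaginary part and use \eqref{nek}. Since $\xi=O(x^2)$ at $0$ and $\xi=O(|x|^{1/6})$ at infinity,
$$0=\int_\R\frac{2\xi\xi'}{xW\cos\theta}\,dx=-\int_\R\xi^2\Big(\frac1{xW\cos\theta}\Big)'dx .$$
The function $xW\cos\theta=x|Q|^2\Re Q$ has positive derivative by Proposition~\ref{inner}. Hence $\xi=0$ and $\omega=0$.

In case 2, write $x\omega=\Phi_1+i\Phi_2$, with $\Phi_j$ holomorphic and real for $\zeta>0$. The even and odd parts of \eqref{nek} are
$$\Delta_e(\zeta\partial_\zeta)\Phi_1=0,\qquad\Delta_o(\zeta\partial_\zeta)\Phi_2=0,$$
where $e^{\pm i\pi\zeta\partial_\zeta/6}$ is the rotation of $\zeta$ by $\pm\pi/6$. Also $|\Phi_j|\lesssim|\zeta|^{1/2}+|\zeta|^{16/5}$. We apply the Mellin transform $\hat f(p)=\int_0^\infty f(\zeta)\zeta^{-p-1}d\zeta$, as in \cite{ko}. Let $\Delta$ be the symbol belonging to $\Phi_j$, and let
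$$f:=\Delta(\zeta\partial_\zeta)\frac{\Phi_j}{1+\zeta^4}=-\Delta(\zeta\partial_\zeta)\frac{\zeta^4\Phi_j}{1+\zeta^4}.$$
Then $\hat f$ is holomorphic and rapidly decreasing in $-\frac45<\Re p<\frac92$. The two parts of $\Phi_j$ have the transforms $\hat f/\Delta$ on $\Re p=\frac14$ and $-\hat f/\Delta$ on $\Re p=4$. So $-\Phi_j$ is the sum of the residues of $\zeta^p\hat f/\Delta$ between these lines. This gives $x\omega=c\zeta$ with $c$ real, that is $\omega=ic\zeta^{-2}$ and $\dot k=-2ic\log\zeta+\text{const}$. Across $x=0$, the function $\Re\dot k$ jumps by $2\pi c/3$, while $|Q|^2\Re\omega$ jumps by $\sqrt3\,c$. Hence $c=0$.
\end{proof}

\subsection{The equation for the profile}\label{profile}
Let $m=\gamma-1-\bar n$ and $b_0\in\R$. Given $r,q$, define
\begin{equation}\label{N}
\begin{gathered}
u:=\PP(qr^*-q^*r)+b_0,\qquad k:=\PP(qq^*),\\
\mathcal N(r,q):=\big(mr-\gamma xr'+ur'-u'r,\ \ n(q-2i)-\gamma xq'+uq'+rk'\big).
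\end{gathered}
\end{equation}
By Appendix~\ref{idenss}, the pair $(R,F)$ of Theorem~\ref{th1} is a solution if $\mathcal N(r_*,q_*)=0$. We put
$$(r,q)=(3Q_\ep,Q_\ep)+v,\qquad n=1+\dot n,\qquad\gamma=3+\dot\gamma,\qquad \dot m:=\dot\gamma-\bar{\dot n},$$
and $\chi:=(\dot n,\dot\gamma,b_0)\in\C\times\R^2$. All linear maps below are real linear. Let
$$\varpi:=\rho^{-1/2}+\rho^{2/5},\qquad\varpi_0:=\rho^{1/3}+\rho^{2/5}.$$
For $0\le\ep\le1$, let $X_\ep$, $Y_\ep$ be the spaces of pairs of holomorphic functions in $D_\ep$ with finite norms
$$\|v\|_{X_\ep}:=\sup\frac{|v|+\rho|v'|}{\varpi},\qquad\|h\|_{Y_\ep}:=\sup\frac{|h|}{\rho^{-5/6}+\rho^{2/5}} .$$
The constants in this section do not depend on $\ep$.

By \eqref{steady}, the value of $\mathcal N$ at $(v,\chi)=0$ is $E_\ep:=(1-3x\partial_x)(3Q_\ep,Q_\ep)$. Let $H_a:=(1-3x\partial_x)(3J_a,J_a)$ and $a_\ep:=a_1\ep^{-ip_0/3}$. By \eqref{tail},
\begin{equation}\label{error}
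\|E_\ep\|_{Y_\ep}\lesssim\ep,\qquad \ep^{-1}E_\ep-H_{a_\ep}\to0\quad\text{locally uniformly in }D_0\text{ as }\ep\to0 .
\end{equation}
The derivative $L_\ep(v,\chi)$ of $\mathcal N$ at $(v,\chi)=0$ has the components
\begin{equation}\label{L}
\begin{aligned}
&(1-3x\partial_x)v_1+3(\dot uQ_\ep'-\dot u'Q_\ep)+3(\dot m-\dot\gamma x\partial_x)Q_\ep,\\
&(1-3x\partial_x)v_2+\dot uQ_\ep'+v_1K_\ep'+3Q_\ep\dot k'+(\dot n-\dot\gamma x\partial_x)Q_\ep-2i\dot n,
\end{aligned}
\end{equation}
where
$$\dot u=\PP\big(Q_\ep^*(3v_2-v_1)-Q_\ep(3v_2-v_1)^*\big)+b_0,\qquad \dot k=\PP(Q_\ep^*v_2+Q_\ep v_2^*).$$
If $\|v\|_{X_\ep}+|\chi|\le1$, then by Lemma~\ref{lemP},
\begin{equation}\label{uk}
|\dot u|+\rho|\dot u'|+|\dot k|+\rho|\dot k'|\lesssim\varpi\varpi_0\approx\rho^{-1/6}+\rho^{4/5}.
\end{equation}
So the terms of \eqref{L} that contain $\dot u$, $\dot k$ or $K_\ep$ are
\begin{equation}\label{cubic}
O(\varpi\varpi_0^2/\rho)=O(\rho^{-5/6}+\rho^{1/5}),
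\end{equation}
and $L_\ep$ is bounded into $Y_\ep$. This includes the case $\ep=0$. To remove the rotation and the two scalings we impose
\begin{equation}\label{norm}
v_1(-i)=0,\qquad\Re v_2(-i)=0 .
\end{equation}

Call $a\in\C$ \emph{admissible} if $L_0(v,\chi)+H_a=0$ for some $v\in X_0$ and some $\chi$. The admissible numbers form a real subspace of $\C$. Theorem~\ref{th1} will follow from two propositions.

\begin{proposition}\label{outer}
1. The space of admissible numbers has real dimension at most one.

2. If $v\in X_0$ satisfies \eqref{norm} and $L_0(v,\chi)=0$, then $(v,\chi)=0$.
\end{proposition}

Fix $a_0$ that is not admissible, with $|a_0|=|a_1|$. Let $H^\ep(x):=H_{a_0}(x-i\ep)$, so that $|H^\ep|\lesssim\rho^{-2/3}$ in $D_\ep$. For $\ep>0$, let $X_\ep^\circ$ be the subspace of $X_\ep$ defined by \eqref{norm} and $v_2(0)=0$.

\begin{proposition}\label{invert}
For small $\ep>0$, the map $(v,\chi,\mu)\mapsto L_\ep(v,\chi)+\mu H^\ep$ is an isomorphism from $X^\circ_\ep\times(\C\times\R^2)\times\R$ onto $Y_\ep$. Its inverse is bounded uniformly in $\ep$.
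\end{proposition}

\subsection{The proof of Proposition~\ref{outer}}
Let $L_0(v,\chi)+H_a=0$. We regard all functions as functions of $\zeta$.

\subsubsection*{Step 1. Reduction to a scalar equation}
For $p=\pm ip_0$, the equation $\Delta_o(p)=0$ can be written as $\frac2{1-p}\cos\frac{\pi(p-1)}6=\cos\frac{\pi(p-3)}6$. Hence the quadruple
$$\Big(3J_a,\ J_a,\ 0,\ \frac{2a\,\zeta^{-1+ip_0}}{1-ip_0}+\frac{2\bar a\,\zeta^{-1-ip_0}}{1+ip_0}\Big)$$
solves \eqref{linsteady} with $\ep=0$. Add it to $(v_1,v_2,\dot u,\dot k)$, and call the sum $(\dot r,\dot q,\dot u,\dot k)$. For the sum, both expressions \eqref{L} vanish and the boundary relations in \eqref{linsteady} hold. For $t>0$ let $c:=-2i\dot n\,t\log t$, and
\begin{equation}\label{lift}
\begin{aligned}
\dot R&:=t\,\dot r(\zeta/t)+(3\dot m-\dot\gamma)\zeta\log t,\\
\dot F&:=t\,\dot q(\zeta/t)+(\dot n-\dot\gamma/3)\zeta\log t+c,\\
\dot U&:=t^2\dot u(\zeta/t)-3\bar c\,\zeta,\\
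\dot K&:=t^2\dot k(\zeta/t)+2(\Re\dot n-\dot\gamma/3)\zeta^2\log t+\bar c\,\zeta .
\end{aligned}
\end{equation}
These functions solve \eqref{B1}, the time dependent equation linearized at the corner flow. Indeed the terms with $\log t$ cancel, because $\Im\dot m=\Im\dot n$ and $\dot m+2\Re\dot n-\dot\gamma=\dot n$, and the other terms are \eqref{L}. Let
$$V:=-\dot U/(3\zeta),\qquad\Phi:=2iV-\dot K_t,$$
and write $\Phi=\varphi+i\psi$ on the real line. By Appendix~\ref{idenlin},
\begin{gather}
\partial_\zeta V=\tfrac i3\dot R_t,\qquad\partial_\zeta\Phi=-i\zeta\dot F_{tt}-V_t,\label{VPhi}\\
|\sigma|(\partial_t+\partial_\sigma)\varphi=-\sqrt3\,\Im(\zeta V_t),\label{bern}\\
(\partial_t+\partial_\sigma)\,|\sigma|\,(\partial_t+\partial_\sigma)\varphi=\sqrt3\,\psi_\sigma .\label{scalar}
\end{gather}

\subsubsection*{Step 2. Behavior at zero and at infinity}
Let $\Phi_j:=\partial_t^j\Phi|_{t=1}$. As $\zeta\to0$, we have $(\dot R,\dot F)=t\,(3J_a,J_a)(\zeta/t)+O(|\zeta|^{-3/2})$, and this may be differentiated in $t$. In \eqref{VPhi}, a term $(\dot R,\dot F)=(3,1)t^{3-p}\zeta^{p-2}$ contributes $\frac i{p-1}\zeta^{p-1}\partial_tt^{3-p}$ to $V$, and $\frac i{1-p}\zeta^p\partial_t^2t^{3-p}$ to $\Phi$. The remainder contributes $O(|\zeta|^{-1/2})$ to $V$ and to $\partial_\zeta\Phi$. So every $\Phi_j$ is bounded near $0$, and
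\begin{equation}\label{zero}
\Phi_6=i\big(a'\zeta^{ip_0}+\overline{a'}\zeta^{-ip_0}\big)+\text{const}+O(|\zeta|^{1/2}),
\end{equation}
where $a'$ is $a$ times a fixed nonzero number.

At infinity we claim that, with real constants $c_j$,
$$\Phi_j=ic_j+O(|\zeta|^{17/5-j}),\qquad0\le j\le6 .$$
By \eqref{uk}, every $\Phi_j$ is $O(|\zeta|^{12/5})$, and this covers $j=0,1$. Suppose the claim holds for $j$ and $j+1$. Apply $\partial_t^j$ to \eqref{scalar} and solve for the term $|\sigma|\partial_t^{j+2}\varphi$. This gives $\Phi_{j+2}+\Phi_{j+2}^*=O(|\zeta|^{17/5-j-2})$ in a sector about the real $x$ axis. Lemma~\ref{lemP} and Liouville's theorem then give the claim for $j+2$.

Let $\Psi:=\Phi_6-ic_6$. Then
\begin{equation}\label{Psi}
|\Psi|\lesssim\min(1,|\zeta|^{-13/5})
\end{equation}
in a sector $|\arg\zeta|<\Theta$ with $\Theta>\pi/6$. The logarithms in \eqref{lift} disappear after differentiation, so $\partial_t^6\Phi=t^{-5}\Phi_6(\zeta/t)$. Write $\Psi(e^{\pm i\pi/6}y)=\varphi_\pm(y)+i\psi_\pm(y)$ for $y>0$. Then \eqref{scalar} becomes
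\begin{equation}\label{ode}
\mathsf D_\pm^2\varphi_\pm=\pm\sqrt3\,y\partial_y\psi_\pm,\qquad\mathsf D_\pm:=(1\mp y)y\partial_y\mp5y .
\end{equation}

\subsubsection*{Step 3. Continuation to a wider sector}
Let $\Psi_+(y):=\Psi(e^{i\pi/6}y)$ and $\Psi_+^\sharp(y):=\overline{\Psi_+(\bar y)}$. Substitute $\varphi_+=(\Psi_++\Psi_+^\sharp)/2$ and $\psi_+=(\Psi_+-\Psi_+^\sharp)/(2i)$ in \eqref{ode}. We get a linear second order ODE for $\Psi_+$ in the variable $\log y$. Its source is determined by $\Psi_+^\sharp$, which is holomorphic for $0\le\arg y<\Theta+\pi/6$. After division by $(1-y)^2$, all coefficients are bounded on closed subsectors of $0<\arg y<\pi$.

Start from a ray with small positive argument, where $\Psi_+$ is already defined, and solve along circular arcs. By Gronwall's inequality, $\Psi$ extends to $\arg\zeta<\Theta+\pi/3$, with the bound \eqref{Psi} on closed subsectors. The other side is treated in the same way; its singular point $y=-1$ is not reached. Doing this twice, we get \eqref{Psi} for $|\arg\zeta|\le5\pi/6$. So $\varphi_\pm$ are holomorphic and satisfy the same bound for $|\arg y|\le2\pi/3$.

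\subsubsection*{Step 4. A periodic function}
For $-\frac{13}5<\Re p<0$, define $f_e,f_o$ by
$$f_e(p)\pm f_o(p)=\frac1{\Gamma(p+5)}\int_0^\infty\varphi_\pm(y)\,y^{-p-1}dy .$$
By Step 3 and Stirling's formula, $f_e$ and $f_o$ are $O(e^{-\pi|\Im p|/6})$ on closed substrips. Since $\Psi$ is holomorphic, a rotation of the ray of integration shows that the same transform of $\psi_\pm$ is $\pm\tan\frac{\pi p}6\,f_e-\cot\frac{\pi p}6\,f_o$. Under this transform, $\mathsf D_\pm$ acts as $f(p)\mapsto pf(p)\mp f(p-1)$. Let
$$d_e(p):=\frac{p\,\Delta_e(p)}{\cos(\pi p/6)},\qquad d_o(p):=\frac{p\,\Delta_o(p)}{\sin(\pi p/6)} .$$
Both functions are even. For $-\frac35<\Re p<0$, \eqref{ode} becomes
\begin{equation}\label{rec}
\begin{aligned}
d_e(p)f_e(p)&=(2p-1)f_o(p-1)-f_e(p-2),\\
d_o(p)f_o(p)&=(2p-1)f_e(p-1)-f_o(p-2).
\end{aligned}
\end{equation}
This continues $f_e,f_o$ meromorphically to $\Re p<1$, with exponential decay in $\Im p$. By \eqref{zero}, $f_e$ has at most a simple pole at $0$. The function $f_o$ has at most simple poles at $\pm ip_0$, with residues $\alpha$ and $\bar\alpha$, where $\alpha$ is $a$ times a fixed nonzero number. There are no other poles.

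Let $\tilde f_e,\tilde f_o,\tilde\alpha$ come from a second solution, and set
\begin{align*}
B_e(p)&:=d_e(p)f_e(p)\tilde f_e(-p)+f_o(p-1)\tilde f_o(-p-1),\\
B_o(p)&:=d_o(p)f_o(p)\tilde f_o(-p)+f_e(p-1)\tilde f_e(-p-1).
\end{align*}
In $|\Re p|<1$ the function $B_e$ is holomorphic, because $d_e$ has a double zero at $0$. The function $B_o$ has at most simple poles at $\pm ip_0$. For $0<\Re p<1$, use \eqref{rec} for $f_e$ at $p$, and for $\tilde f_o$ at $1-p$:
\begin{align*}
B_e(p)&=f_o(p-1)\big[(2p-1)\tilde f_e(-p)+\tilde f_o(-p-1)\big]-f_e(p-2)\tilde f_e(-p)\\
&=-d_o(p-1)f_o(p-1)\tilde f_o(1-p)-f_e(p-2)\tilde f_e(-p)=-B_o(p-1).
\end{align*}
In the same way $B_o(p)=-B_e(p-1)$. So $B_o$ extends to a meromorphic function of period $2$. Its poles lie in $\pm ip_0+2\mathbb Z$, and it tends to zero as $|\Im p|\to\infty$. The sum of its residues in a period strip must vanish:
$$d_o'(ip_0)\big(\bar\alpha\tilde\alpha-\alpha\bar{\tilde\alpha}\big)=0 .$$
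So $\alpha$ and $\tilde\alpha$ are linearly dependent over $\R$. This proves part 1.

Now let $a=0$, and take the second solution equal to the first. Then $B_o$ is entire, so $B_o\equiv0$. For real $s$,
$$0=B_o(is)=d_o(is)|f_o(is)|^2+|f_e(is-1)|^2,$$
and $d_o(is)=\sqrt3\,s\coth\frac{\pi s}6-s^2>0$ for $|s|<p_0$. Hence $f_e=f_o=0$, and $\Psi=0$.

\subsubsection*{Step 5. Conclusion}
We still assume $a=0$. By \eqref{bern} and $\Psi=0$, the function $\zeta\partial_t^7V$ is real on the real line. It is $O(|\zeta|^{1/2})$ at $0$ and $O(|x|^{4/5})$ at infinity, so it vanishes. By \eqref{VPhi}, $(\dot R,\dot F)$ is a polynomial in $t$. Differentiating \eqref{B1} in $t$, we see that the leading coefficient of this polynomial solves \eqref{linsteady}. So it has the form in part 2 of Lemma~\ref{liouville}. On the other hand, by \eqref{lift},
\begin{equation}\label{hom}
(\zeta\partial_\zeta+t\partial_t-1)(\dot R,\dot F)=\big((3\dot m-\dot\gamma)\zeta,\ (\dot n-\dot\gamma/3)\zeta-2i\dot nt\big).
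\end{equation}
For $j\ge2$ the coefficient of $t^j$ is therefore homogeneous of negative degree in $\zeta$. So the polynomial has degree at most one. For the coefficient of $t$, \eqref{hom} gives $c_1=\dot n=0$.

For $\lambda\in\C$, the pair $(-3\lambda\zeta,\bar\lambda(\zeta-2it))$ belongs to a solution of \eqref{B1}, and it is annihilated by the operator in \eqref{hom}. Subtracting it for a suitable $\lambda$, we are left with a pair independent of $t$. Lemma~\ref{liouville} applies again, and now \eqref{hom} gives $c_2=\dot\gamma=0$. Thus
$$v=\big(-3(\lambda+2c_1)\zeta,\ \bar\lambda(\zeta-2i)+c_1\zeta\big).$$
At $x=-i$ we have $\zeta=1$, so \eqref{norm} gives $\lambda=c_1=0$. Finally $b_0=0$ by \eqref{L}. \qed

\subsection{The proof of Proposition~\ref{invert}}

\subsubsection*{Step 1. An estimate with a lower order term}
Let $\mathcal C$ be the part of $D_\ep$ where $\Im x\ge\frac\delta2(\ep+|\Re x|)$, and let $w_\ep:=3(x-Q_\ep Q_\ep^*)$. For small $\ep$,
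\begin{equation}\label{ell}
\Re\frac{w_\ep}{x-1}\gtrsim\frac{\rho^{2/3}+\rho}{\jap x},\qquad|x-1|\approx\jap x\qquad\text{on }\mathcal C .
\end{equation}
Indeed, for small $|x|$ the term $Q_\ep Q_\ep^*$ dominates, and for large $|x|$ the term $x$ dominates. In between, the quotient converges uniformly to $3\sigma^2/(1+\sigma+\sigma^2)$.

Let $\|v\|_0:=\sup|v|/\varpi$. Outside $\mathcal C$, Cauchy's estimate gives $\rho|v'|\lesssim\varpi\|v\|_0$. On $\mathcal C$ the same bound holds for $(v^*)'$. So Lemma~\ref{lemP} shows that on $\mathcal C$,
\begin{equation}\label{principal}
L_\ep(v,\chi)=-w_\ep v'-(9Q_\ep Q_\ep^*v_2',\,0)+O\big((\rho^{-5/6}+\rho^{2/5})(\|v\|_0+|\chi|)\big).
\end{equation}
By \eqref{ell} we can solve for $v_2'$, and then for $v_1'$. This gives
$$\|v\|_{X_\ep}\lesssim\|L_\ep(v,\chi)\|_{Y_\ep}+|\chi|+\|v\|_0 .$$
For $|x|\ge M\ge1$, by \eqref{cubic},
$$|(1-3x\partial_x)v|\lesssim|x|^{2/5}\big(\|L_\ep(v,\chi)\|_{Y_\ep}+|\chi|+M^{-1/5}\|v\|_{X_\ep}\big).$$
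We integrate along rays from $|x|=M$, using $\frac25>\frac13$. For a large fixed $M$ we obtain
\begin{equation}\label{apriori}
\|v\|_{X_\ep}\lesssim\|L_\ep(v,\chi)\|_{Y_\ep}+|\chi|+\sup_{|x|\le M}|v|/\varpi .
\end{equation}

\subsubsection*{Step 2. The index}
Fix a small $\ep>0$. The operator $1-3x\partial_x:X_\ep\to Y_\ep$ is invertible, with inverse
$$h\mapsto h(0)-\frac13\int_0^1\big(h(sx)-h(0)\big)s^{-4/3}ds .$$
Join it to $L_\ep(\cdot,0)$ by the two paths
$$1-3(x-s)\partial_x\qquad\text{and}\qquad(1-s)\big(1-3(x-1)\partial_x\big)+sL_\ep(\cdot,0),\qquad0\le s\le1 .$$
On $\mathcal C$ all these operators have the triangular form \eqref{principal}. By \eqref{ell}, the diagonal coefficient is at least $c(\ep)\jap x$ in modulus. At infinity they differ from $(1-3x\partial_x)v$ by $O(|x|^{1/5}\|v\|_{X_\ep})$. So they satisfy \eqref{apriori}, with constants that may depend on $\ep$. The last term of \eqref{apriori} is a compact seminorm, by the Arzel\`a--Ascoli theorem. Hence the operators are semi-Fredholm, and by continuity they all have index $0$. The map in the proposition has five more real unknowns and five real constraints. So its index is also $0$.

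\subsubsection*{Step 3. The uniform bound}
It remains to rule out a sequence $\ep\to0$ along which
$$\|v\|_{X_\ep}+|\chi|+|\mu|=1,\qquad v\in X^\circ_\ep,\qquad\|L_\ep(v,\chi)+\mu H^\ep\|_{Y_\ep}\to0 .$$
Along a subsequence, $\chi$ and $\mu$ converge, and $v$ converges locally uniformly in $D_0$. By dominated convergence the limit solves $L_0(v,\chi)+H_{\mu a_0}=0$. Since $a_0$ is not admissible, the limit of $\mu$ is zero. By Proposition~\ref{outer}, so are the limits of $v$ and $\chi$.

By \eqref{apriori} there are bounded points $x_\ep\in D_\ep$ with $|v(x_\ep)|\gtrsim\varpi(x_\ep)$. The functions $v$ are uniformly Lipschitz away from $0$, so $x_\ep\to0$. Let $\lambda:=\ep+|x_\ep|$, and assume $\ep/\lambda\to\ep'\in[0,1]$. By \eqref{uk}, a subsequence of
$$\big(\lambda^{1/2}v(\lambda x),\ \lambda^{1/6}\dot u(\lambda x),\ \lambda^{1/6}\dot k(\lambda x)\big)$$
converges locally uniformly in $D_{\ep'}$. The limit satisfies $|v|\le(\ep'+|x|)^{-1/2}$ and $|\dot u|\lesssim(\ep'+|x|)^{-1/6}$. If $\ep'>0$, it has $v_2(0)=0$. Also $v\not\equiv0$, by the uniform Lipschitz bound near $x_\ep/\lambda$.

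Evaluate the equation at $\lambda x$ and multiply it by $\lambda^{5/6}$. The terms $(1-3x\partial_x)v$ and $\mu H^\ep$, and those containing $\dot n,\dot m,\dot\gamma$, tend to zero. So the limit solves \eqref{linsteady} with parameter $\ep'$. This contradicts Lemma~\ref{liouville}. \qed

\subsection{Completing the proof of Theorem~\ref{th1}}\label{complete}
We first solve
\begin{equation}\label{reduced}
\mathcal N+\mu H^\ep=0,\qquad v\in X_\ep^\circ,\qquad\|v\|_{X_\ep}+|\chi|+|\mu|\le C_0\ep .
\end{equation}
Note that $\ep\varpi\le\ep^{1/6}\varpi_0$. So on this ball, by Lemma~\ref{lemP},
\begin{equation}\label{small}
|v|+\rho|v'|\lesssim\ep^{1/6}\varpi_0,\qquad|u|+\rho|u'|+\rho|k'-K_\ep'|\lesssim\ep\varpi\varpi_0\le\ep^{1/6}\varpi_0^2 .
\end{equation}
In the derivative of $\mathcal N$, each term that is not in $L_\ep$ contains one of these small factors, or a factor $\chi$. Estimating as in \eqref{uk} and \eqref{cubic}, we see that this derivative differs from $L_\ep$ by $O(\ep^{1/6})$ in operator norm. By \eqref{error}, Proposition~\ref{invert} and the contraction principle, \eqref{reduced} has a unique solution for a suitable $C_0$ and all small $\ep$. By uniqueness and Montel's theorem, $\mu=\mu(\ep)$ is continuous.

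As $\ep\to0$, the number $a_\ep$ runs around the circle of radius $|a_1|>0$ infinitely often. Choose a sign, and a sequence $\ep\to0$ with $a_\ep=\pm a_0$. Divide \eqref{reduced} by $\ep$, and pass to a subsequence along which $\ep^{-1}(v,\chi,\mu)$ converges, with $\mu/\ep\to\mu_0$. By \eqref{error}, $(\mu_0\pm1)a_0$ is admissible. Hence $\mu_0=\mp1$. So $\mu(\ep)$ changes sign infinitely often, and it vanishes along a sequence $\ep\to0$. For these $\ep$ we have solutions $(r_*,q_*)$ of $\mathcal N=0$, with $\gamma-3$ and $n-1$ of order $\ep$.

For $|x|\ge1$, the equation says that $(m-\gamma x\partial_x)r_*$ and $(n-\gamma x\partial_x)q_*$ are $O(|x|^{1/5})$. Integrating, we get in $D_\ep$, uniformly in $\ep$,
\begin{equation}\label{far}
|r_*|+|q_*|\lesssim\jap x^{3/8},\qquad r_*=c_*(ix)^{m/\gamma}+O(|x|^{1/5})\quad(|x|\ge1).
\end{equation}
By \eqref{small}, $r_*/(3Q_\ep)\to1$ uniformly on bounded sets. Comparing with \eqref{far} at $|x|=M$ for large $M$, we get $c_*\to3$. It follows that $r_*\ne0$ on $\overline P_-$, and that
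\begin{equation}\label{close}
\sup_{\overline P_-}\Big|\log\frac{r_*}{3Q_\ep}-\Big(\frac m\gamma-\frac13\Big)\log(1+ix)\Big|\to0\qquad\text{as }\ep\to0 .
\end{equation}
This proves Theorem~\ref{th1}. \qed

\section{The proof of Theorem~\ref{th2}}\label{proof2}

Fix one of the profiles of \S\ref{complete}, with $\ep$ small, together with its $n,\gamma,b_0$. Constants may now depend on the profile. We construct a solution of \eqref{dy} for $0<t\le1$ that becomes singular as $t\to0$. By Appendix~\ref{idenss}, in the variables $x/t^\gamma$ and $\tau=-\log t$ the equation is
\begin{equation}\label{flow}
\partial_\tau(r,q)=\mathcal N(r,q)+ige^{-\beta_1\tau}(0,r),\qquad\beta_1:=\gamma-2\Re n>0 .
\end{equation}
We use a norm that allows faster growth than that of the profile. In such a norm, data that are flat at infinity can be close to the profile.

\subsection{The function spaces}
Let $u_*$ be given by \eqref{N}, and let
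$$w:=\gamma x-u_*-q_*^*r_* .$$
This function is real on $\R$, and $w=\gamma x+O(\jap x^{4/5})$. By \eqref{small}, $w=w_\ep+O(\ep^{1/6}(\rho^{2/3}+\rho))$ in $S_\ep$. As in the proof of \eqref{ell}, $w$ has no real zero outside a small neighborhood of $1$. In that neighborhood it is close to $3(x-x^{2/3})$. So $w$ has exactly one real zero $x_0$, and $\kappa:=w'(x_0)$ is close to $1$.

The function
$$y(x):=(x-x_0)\exp\int_{x_0}^x\Big(\frac\kappa{w(s)}-\frac1{s-x_0}\Big)ds$$
maps a thin sector about $\R$ conformally onto a region containing such a sector, and
$$w\partial_x=\kappa y\partial_y,\qquad\jap y\approx\jap x^{\kappa/\gamma}.$$
Let $\eta_1:=\gamma/(10\kappa)\in(0,1)$. For a small $\delta_1>0$, let $\mathcal S$ be the region where
$$|\Im y|<\delta_1\big(|\Re y|+\jap{\Re y}^{1-\eta_1}\big).$$
It contains a set $S_1$ of small aperture. It is contained in a set $S_1$ whose aperture tends to zero with $\delta_1$. Let $d(y)$ be the distance from $y$ to the boundary of this region, divided by $\jap y$. For $0<\lambda\le1$ and real $s$,
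$$\jap{\lambda s}^{1-\eta_1}-\lambda\jap s^{1-\eta_1}\ge(\lambda^{1-\eta_1}-\lambda)\jap s^{1-\eta_1}.$$
Therefore the region is star-shaped in $y$, and
\begin{equation}\label{inward}
d(\lambda y)\gtrsim d(y)\quad(0<\lambda\le1),\qquad d(e^{-\kappa\tau}y)\gtrsim d(y)+\tau\jap x^{-1/10}\quad(0\le\tau\le1).
\end{equation}

Let $X^s$, $Y^s$ be the spaces of holomorphic functions, or pairs of them, in $\mathcal S$ with finite norms
\begin{align*}
\|v\|_{X^s}&:=\sup\jap x^{-s}\big(|v|+\jap x|v'|+\jap x^2d^{1/2}|v''|\big),\\
\|h\|_{Y^s}&:=\sup\jap x^{-s}\big(|h|+\jap xd^{1/2}|h'|\big).
\end{align*}
Using $\jap y\partial_y$ in place of $\jap x\partial_x$ gives equivalent norms. In each scale the exponents add under multiplication, and $\partial_x$ maps $X^s$ to $Y^{s-1}$. A sequence that is bounded in $X^{s}$ and converges locally uniformly converges in $Y^{s'}$ for every $s'>s$. Functions of $\tau$ with values in these spaces are taken to be bounded, and continuous on $\mathcal S\times[0,1]$.

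Say that $f$ is \emph{regular of order $s$} on a set if $|\partial_x^jf|\lesssim_j\jap x^{s-j}$ there, for all $j$. Let $0<s<1$ and $|f|\lesssim\jap x^s$ in $\mathcal S$. By Lemma~\ref{lemP}, $\PP f$ is regular of order $s$ on the lower half of $\mathcal S$, and $\PP f-f$ is so on the upper half. Hence $\PP$ is bounded on $X^s$ and $Y^s$. The operator
$$\Pi f:=\PP f+(f-\PP f)(i)$$
is a bounded projection onto the subspaces $X_H^s$, $Y_H^s$ of functions that extend to $P_-$ with the bound $O(\jap x^s)$. The elements of its range are regular on the lower half of $\mathcal S$. The elements of its kernel extend to the upper half plane and are regular there.

\subsection{The linearized flow}
The first estimate below is a maximal regularity estimate of the kind in \cite{dg}.

\begin{lemma}\label{transport}
Let $c\in\C$ and $v_\tau+wv'=cv+h_1+h_2$. Then for $0\le\tau\le1$,
$$\|v(\tau)\|_{X^s}\lesssim\|v(0)\|_{X^s}+\sup_{[0,\tau]}\|h_1\|_{Y^{s-1/10}}+\int_0^\tau\|h_2\|_{X^s}.$$
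If $h_1=h_2=0$, the map $v(0)\mapsto v(1)$ has essential spectral radius at most $e^{\Re c-2\gamma/5}$ on $X^{2/5}$.
\end{lemma}

\begin{proof}
The homogeneous solution is $e^{c\tau}v(e^{-\kappa\tau}y,0)$, and we use Duhamel's formula. Only the term with $h_1$ needs comment. If $\|h_1\|_{Y^{s-1/10}}\le1$, then by Cauchy's estimate
$$\jap x^j|\partial_x^jh_1|\lesssim\jap x^{s-1/10}d^{1/2-j},\qquad j=1,2 .$$
Now use \eqref{inward}. The integral $\int_0^1(d+\tau\jap x^{-1/10})^{1/2-j}d\tau$ is at most $2\jap x^{1/10}$ for $j=1$, and at most $2\jap x^{1/10}d^{-1/2}$ for $j=2$.

For the last statement let $s_1:=2\gamma/(5\kappa)<2$. The functions that are $O(y^2)$ at $y=0$ form an invariant subspace of finite codimension. On it the norm is equivalent to
$$\sup|y|^{-s_1}\big(|v|+|y||v_y|+|y|^2d^{1/2}|v_{yy}|\big).$$
By \eqref{inward}, the homogeneous flow multiplies this norm by at most $Ce^{(\Re c-\kappa s_1)\tau}$, for all $\tau\ge0$.
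\end{proof}

Let $\mathcal L$ be the derivative of $\mathcal N$ with respect to $(r,q)$ at the profile.

\begin{proposition}\label{linear}
Let $v(0)\in X_H^{2/5}$, and let $h_1,h_2$ take values in $Y_H^{3/10}$ and $X_H^{2/5}$. Then $v_\tau=\mathcal Lv+h_1+h_2$ has a unique solution in $X_H^{2/5}$ on $[0,1]$. It satisfies the estimate of Lemma~\ref{transport} with $s=2/5$. For $h_1=h_2=0$, the map $\mathcal T:v(0)\mapsto v(1)$ has essential spectral radius less than $1$ on every closed invariant subspace of $X_H^{2/5}$.
\end{proposition}

\begin{proof}
On all of $X^{2/5}$ define
$$\mathcal L_0v:=-wv'+(mv_1-r_*r_*^*v_2',\ nv_2).$$
This system is triangular, and $r_*r_*^*\partial_x$ maps $X^{2/5}$ to $Y^{1/5}$. So the estimate of Lemma~\ref{transport} holds for it. Its time one map $\mathcal T_0$ has essential spectral radius less than $1$, because $\Re m,\Re n<2\gamma/5$.

We claim that $\mathcal L-\mathcal L_0$ is bounded from $X_H^{2/5}$ to $X^{1/5}$. The variations of $u$ and $k$ are
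$$\dot u=\PP(v_2r_*^*+q_*v_1^*-v_2^*r_*-q_*^*v_1),\qquad\dot k=\PP(v_2q_*^*+q_*v_2^*).$$
On the lower half of $\mathcal S$, the function $v$ is regular of order $2/5$, and $\dot u,\dot k$ are regular of order $4/5$. On the upper half, $\dot u-r_*^*v_2+q_*^*v_1$ and $\dot k-q_*^*v_2$ are regular of order $4/5$. Substituting in \eqref{N}, we see that the terms of $\mathcal Lv$ containing $v'$ are there exactly those of $\mathcal L_0v$. On both halves, what remains is regular of order $1/5$, or is $v$ times a regular function of order $-1/5$. This proves the claim.

The operator $\Pi\mathcal L_0$ is bounded from the kernel of $\Pi$ to $X^{1/5}$. Indeed, for $v$ in the kernel $\Pi(xv')$ is a constant. The terms $(w-\gamma x)v'$ and $r_*r_*^*v_2'$ are $O(\jap x^{1/5})$, and they are regular on the upper half of $\mathcal S$. So their images under $\PP$ are regular of order $1/5$ on both halves. Consequently
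$$\tilde{\mathcal L}:=\mathcal L\Pi+(1-\Pi)\mathcal L_0(1-\Pi)=\mathcal L_0+\mathcal K,\qquad\mathcal K:X^{2/5}\to X^{1/5}\text{ bounded}.$$
Picard iteration solves the problem for $\tilde{\mathcal L}$ uniquely in $X^{2/5}$, with the stated estimate. Since $\tilde{\mathcal L}$ commutes with $\Pi$, the solution lies in $X_H^{2/5}$ when the data and the sources are in the range of $\Pi$.

Take a bounded sequence of data in $X^{2/5}$, with $h_1=h_2=0$. By the equation, a subsequence of the solutions $v$ converges locally uniformly on $\mathcal S\times[0,1]$. Then $\mathcal Kv$ converges locally uniformly, and it is bounded in $X^{1/5}$. So it converges in $Y^{3/10}$, uniformly in $\tau$. By the estimate for $\mathcal L_0$, the time one map of $\tilde{\mathcal L}$ is a compact perturbation of $\mathcal T_0$. Finally, by Nussbaum's formula \cite{nu} in terms of the measure of noncompactness, the essential spectral radius does not increase on restriction to a closed invariant subspace.
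\end{proof}

\subsection{The initial data and the solution}
Let $v:=(r,q)-(r_*,q_*)$. The remainder $\mathcal N(r,q)-\mathcal Lv$ is a sum of bounded quadratic and cubic maps from $X_H^{2/5}$ to $Y_H^{1/5}$. By Proposition~\ref{linear} and the contraction principle, \eqref{flow} is solvable on $[0,1]$ for small $v(0)$ and $g$. Moreover $\sup_{[0,1]}\|v\|\lesssim\|v(0)\|+g$, and
$$v(1)=\mathcal Tv(0)+\mathcal G(v(0),g).$$
Here $\|\mathcal G(0,g)\|\lesssim g$, and $\mathcal G(\cdot,g)$ has Lipschitz constant $O(\varrho+g)$ on the ball of radius $\varrho$.

Let $\mathcal X$ be the closure of $X_H^{3/8}$ in $X_H^{2/5}$. If $v(0)\in X_H^{3/8}$, then $v(1)\in X_H^{3/8}$. This follows from Lemma~\ref{transport} with $s=3/8$, applied to $v_1$ and then to $v_2$: all source terms are in $Y^{1/5}$ except the gravity term, and $r_*\in X^{3/8}$ by \eqref{far}. So $\mathcal T$ and $\mathcal G(\cdot,g)$ preserve $\mathcal X$.

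Choose $\lambda\in(e^{-\beta_1},1)$ larger than the essential spectral radius of $\mathcal T$ on $\mathcal X$, and such that $\mathcal T$ has no spectrum of modulus $\lambda$. The spectral projection $\Pi^u$ for the exterior of this circle has finite rank. The functions that are $O(\jap x^{-2})$ on $\mathcal S\cup P_-$ are dense in $\mathcal X$, as one sees on multiplying by $(1+ix/N)^{-3}$ with $N$ large. So there is a finite dimensional space $E$ of such functions that $\Pi^u$ maps isomorphically onto its range.

Given $v^0\in\mathcal X$ and a sequence $h_j=O(\lambda^j)$ in $\mathcal X$, there is a unique sequence $v(j)=O(\lambda^j)$ with
$$v(j+1)=\mathcal Tv(j)+h_j,\qquad v(0)-v^0\in E,$$
and it depends boundedly on the data. Indeed we must have $\Pi^uv(j)=-\sum_{l\ge j}\mathcal T^{j-l-1}\Pi^uh_l$. This fixes the element of $E$, and the other component is found by forward iteration. Apply the contraction principle with $h_j=\mathcal G(v(j),ge^{-\beta_1j})$. For all small $v^0\in\mathcal X$ and $g>0$ we get a solution of \eqref{flow} on $[0,\infty)$ with
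\begin{equation}\label{decay}
v(0)-v^0\in E,\qquad\|v(\tau)\|_{X^{2/5}}\lesssim\lambda^\tau\big(\|v^0\|_{X^{2/5}}+g\big).
\end{equation}

We now choose $v^0$. For large $\ell$ let
$$\Xi(x):=\frac\ell{2i}\Big(1-\frac1{(1+ix/\ell)^2}\Big),\qquad v^0:=(r_*,q_*)\circ\Xi-(r_*,q_*).$$
The map $\Xi$ takes $\overline P_-$ into itself, and $\Xi(x)\to x$ locally uniformly as $\ell\to\infty$. In $D_1$ we have $|\Xi|\approx\min(|x|,\ell)$ and $|\Xi'|\lesssim\min(1,\ell/|x|)$. So $\Xi$ maps a set $D_1$ of small aperture, independent of $\ell$, into the domain of the profile. We take $\delta_1$ so small that $\mathcal S$ lies well inside this set. By \eqref{far}, $v^0$ is bounded in $X_H^{3/8}$, and $v^0\to0$ in $X^{2/5}$ as $\ell\to\infty$.

For large $\ell$ and small $g>0$, let $(R,F,U,K)$ be the solution of \eqref{dy} on $0<t\le1$ given by \eqref{decay} and \eqref{ss}. At $t=1$,
\begin{equation}\label{data}
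(R,F+2i)=(r_*,q_*)\circ\Xi+o(1)\jap x^{-2},
\end{equation}
where $o(1)\to0$ as $\ell\to\infty$ and $g\to0$. In particular $R(\cdot,1)$ and $F(\cdot,1)$ are constants plus $O(|x|^{-2})$ at infinity. The first constant is $R_\infty:=r_*(-i\ell/2)\ne0$. Let $F_\infty(t):=F(\infty,1)+igR_\infty(1-t)$.

\subsection{The behavior at infinity}
The estimates below hold on $\overline P_-$ and in a sector $D_0$ of small aperture, independent of $t$. Since $(r,q)$ is bounded in $X_H^{2/5}$,
\begin{equation}\label{Rt}
|R_t|\lesssim t^{\Re m-1}\jap{x/t^\gamma}^{1/5},\qquad|F_t+igR|\lesssim t^{\Re n-1}\jap{x/t^\gamma}^{1/5},\qquad|U(-i,t)|\lesssim t^{-2/3},
\end{equation}
uniformly in $\ell$ and $g$. The first two bounds are $\lesssim t^{-2/3}\jap x^{1/5}$. So $R$ and $F$ have locally uniform limits at $t=0$, which are holomorphic in $D_0$. By \eqref{data} and \eqref{far}, $|R|+|F|\lesssim\ell^{7/40}\jap x^{1/5}$ for all $t$.

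By Liouville's theorem, $U$ and $K$ differ from $\PP(FR^*-F^*R)$ and $\PP(FF^*)$ by functions of $t$. The one in $K$ does not enter the equation, and the one in $U$ is controlled by \eqref{Rt}. So Lemma~\ref{lemP} and \eqref{dy} give, uniformly in $\ell$ and $g$,
\begin{equation}\label{Rt2}
|R_t|+|F_t+igR|\lesssim t^{-2/3}\ell^{21/40}|x|^{-2/5},\qquad|x|\ge1 .
\end{equation}
Now let the constants depend on $\ell$. Integrating \eqref{Rt2} in $t$ shows that $R-R_\infty$ and $F-F_\infty$ are $O(|x|^{-2/5})$. Then $U',K'=O(|x|^{-7/5})$ by Lemma~\ref{lemP}, so the exponent $-2/5$ in \eqref{Rt2} improves to $-7/5$. One more repetition, with $s_1=-4/5$ in Lemma~\ref{lemP}, improves it to $-9/5$. Thus
\begin{equation}\label{flat}
|R-R_\infty|+|F-F_\infty(t)|\lesssim\jap x^{-9/5},\qquad0\le t\le1 .
\end{equation}

\subsection{The chord-arc interfaces}
Let $R^\circ(x,t):=t^mr_*(\Xi(x)/t^\gamma)$. We claim that
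\begin{equation}\label{model}
R/R^\circ\to1\quad\text{uniformly on }\overline P_-\times(0,1],\quad\text{as }\ell\to\infty,\ g\to0 .
\end{equation}
Fix a large $M$. For $|x|\le Mt^\gamma$ the claim follows from \eqref{decay}, and for $t=1$ it follows from \eqref{data}. For $|x|>Mt^\gamma$, let $t_1:=\min(1,(|x|/M)^{1/\gamma})\ge t$, so that the claim holds at $(x,t_1)$. Integrate \eqref{Rt} if $|x|\le\ell$, and \eqref{Rt2} if $|x|\ge\ell$. Since $\Re m/\gamma\ge\frac3{10}$, we get for $\ell\ge M$
\begin{equation}\label{frozen}
|R(x,t)-R(x,t_1)|\lesssim M^{-1/10}|\Xi(x)|^{\Re m/\gamma}.
\end{equation}
By \eqref{far}, $R^\circ(x,s)=c_*(i\Xi(x))^{m/\gamma}(1+O(M^{-1/10}))$ for $0<s\le t_1$. The constants do not depend on $M$, so \eqref{model} follows.

In particular $R\ne0$ on $\overline P_-$ for $t>0$, and $R(x,0)\ne0$ for real $x\ne0$. By \eqref{model} and \eqref{close},
$$\frac1R=\frac{t^{-m}e^{\Lambda}}{3Q_\ep(\Xi/t^\gamma)},\qquad\Lambda=\Big(\frac13-\frac m\gamma\Big)\log(1+i\Xi/t^\gamma)+\Lambda_1 .$$
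Here $\|\Lambda_1\|_{L^\infty}$ is as small as we like, if we first take $\ep$ small, and then $\ell$ large and $g$ small. The function $1+i\Xi/t^\gamma$ is rational of degree two, with no zeros or poles in $\overline P_-$. So the BMO norm of its logarithm is bounded by an absolute constant, and $\Lambda$ is small in BMO. Since $|\arg Q_\ep|\le\pi/3$ on $\overline P_-$, Lemma~\ref{chord} gives \eqref{ca} for $Z'=1/R$ and all $0<t\le1$.

\subsection{Completing the proof of Theorem~\ref{th2}}
Fix such $\ep,\ell,g$. Define $\tilde Z$ by \eqref{frame}, and use the time variable $T^*(1-t)$, where $T^*:=\sqrt g\,|R_\infty|$. By \S\ref{equation}, $\tilde Z$ solves \eqref{ww}. By \eqref{flat}, $\tilde Z-x=c(t)+O(|x|^{-4/5})$. The velocity vanishes at infinity, so $\Im c$ is constant, and we take it to be zero. By \eqref{ca} and the argument principle, $\tilde Z$ is one-to-one on $\overline P_-$. So we have a solution of \eqref{euler}.

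For $t>0$ the solution is holomorphic across $\R$. By \eqref{flat}, the equation and Cauchy's estimates, it lies in the Sobolev spaces of part 1. Its kinetic and potential energies are finite by \eqref{flat}. This proves part 1.

The velocity is bounded by \eqref{flat}. The function $\partial_tZ(-i,t)=-(U/R)(-i,t)$ is integrable in $t$ by \eqref{Rt}, and $|Z'|\lesssim1+|x|^{-3/8}$ by \eqref{model}. So $Z$ converges locally uniformly as $t\to0$, and \eqref{ca} passes to the limit. This proves part 2.

Up to constant factors, the velocity gradient and the curvature have the moduli
$$|RF'|=t^{-1}|rq'|,\qquad |R|\,\Big|\Im\frac{R'}R\Big|=t^{-1-\Re n}\,|r|\,\Big|\Im\frac{r'}r\Big| .$$
The functions of $r,q$ on the right are uniformly bounded. By \eqref{decay} they converge locally uniformly to their values at the profile, which are not identically zero. This proves part 3, with $\beta=1+\Re n$.

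Finally, let $t=0$ and $x\to0$ in \eqref{frozen}. Then $t_1\to0$, so by \eqref{decay} and \eqref{far},
$$\limsup_{x\to0}\big|R(x,0)(ix)^{-m/\gamma}-c_*\big|\lesssim M^{-1/10}$$
for every $M$. Hence $1/R(x,0)=c_*^{-1}(ix)^{-m/\gamma}(1+o(1))$. Integrating gives part 4, with $\nu=1-m/\gamma$. As $\ep\to0$ we have $\beta\to2$ and $\nu\to2/3$. \qed

\appendix

\section{Basic analysis preparations}\label{ineq}

\begin{lemma}\label{lemP}
Let $0\le\ep\le1$, $-1<s_0<0$ and $0<|s_1|<1$. Let $\omega:=\rho^{s_0}$ for $\rho\le1$, and $\omega:=\rho^{s_1}$ for $\rho\ge1$. Let $f$ be holomorphic in $S_\ep$, with $|f|\le\omega$. Then $\PP f$ extends to $D_\ep$, and $\PP f-f$ extends to the upper half plane. For $j\ge0$, uniformly in $\ep$,
\begin{align*}
|\partial_x^j(\PP f-c)|&\lesssim\omega\rho^{-j}\qquad(\Im x\le0),\\
|\partial_x^j(\PP f-f-c)|&\lesssim\omega\rho^{-j}\qquad(\Im x\ge0).
\end{align*}
Here $c=0$ if $s_1>0$, and $c=\frac1{2\pi i}\int\frac{yf(y)}{1+y^2}dy$ if $s_1<0$.
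\end{lemma}

\begin{proof}
Let $\Gamma_\pm$ be the curves $\Im y=\pm\frac\delta2(\ep+|\Re y|)$. By Cauchy's theorem, $\PP f$ is given below $\Gamma_+$ by the integral over $\Gamma_+$, and $\PP f-f$ is given above $\Gamma_-$ by the integral over $\Gamma_-$. In the two cases of the lemma we then have $|x-y|\gtrsim\rho(x)+\rho(y)$. If $j\ge1$ or $s_1<0$, the bound follows from
$$\int_{\Gamma_\pm}\frac{\omega(y)\,|dy|}{(\rho(x)+\rho(y))^{j+1}}\lesssim\frac{\omega(x)}{\rho(x)^{j}} .$$
If $j=0$ and $s_1>0$, we bound the two terms of the kernel separately for $|y|\le2\jap x$. For $|y|\ge2\jap x$ their sum is $O(\jap x|y|^{-2})$.
\end{proof}

\begin{lemma}\label{roots}
In $|\Re p|\le5$ the zeros of $\Delta_e$ are $0,\pm1$. Those of $\Delta_o$ are $\pm ip_0$, where $p_0\tanh(\pi p_0/6)=\sqrt3$. They are all simple.
\end{lemma}

\begin{proof}
Let $p\ne0$ be a zero, and let $Y(s)=\cos ps$ or $\sin ps$, respectively. Then $\sqrt3\,Y'=-p^2Y$ at $s=\pi/6$. So
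$$0<\int_0^{\pi/6}|Y'|^2=p^2\Big(\int_0^{\pi/6}|Y|^2-\frac{|Y(\pi/6)|^2}{\sqrt3}\Big),$$
and $p^2$ is real. On $[0,3)$, the strictly convex function $\sqrt3\tan\frac{\pi p}6-p$ has exactly the simple zeros $0$ and $1$. On $[3,5]$ we have $\Delta_e<0$. There is no nonzero imaginary zero of $\Delta_e$, because $\sqrt3\pi/6<1$. Next, $\Delta_o>0$ on $[0,3]$. On $(3,5]$ we have $p\tan\frac{\pi p}6\le-5/\sqrt3<-\sqrt3$, so $\Delta_o\ne0$. Finally, $s\tanh\frac{\pi s}6$ increases from $0$ to $\infty$ with positive derivative for $s>0$.
\end{proof}

\begin{lemma}\label{chord}
There is $\eta_0>0$ with the following property. Let $f$ be holomorphic near $\overline P_-$, with $f\neq 0$ and $|\arg f|\le\pi/3$ on $\overline P_-$. Let $\|\Lambda\|_{BMO(\R)}\le\eta_0$. Then $|\int_Ife^\Lambda|\ge\frac13\int_I|fe^\Lambda|$ for every bounded interval $I$.
\end{lemma}

\begin{proof}
Let a subscript $I$ denote the mean over $I$, and let $z$ be the point at distance $|I|$ below the center of $I$. The positive harmonic functions $\Re f^{5/4}$ and $\Re f^{-1}$ dominate the Poisson integrals of their boundary values. They are comparable to $|f|^{5/4}$ and $|f|^{-1}$. So
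$$\big((|f|^{5/4})_I\big)^{4/5}\lesssim|f(z)|\lesssim\big((|f|^{-1})_I\big)^{-1}\le|f|_I .$$
By the H\"older and John--Nirenberg inequalities, $\int_I|f||e^{\Lambda-\Lambda_I}-1|\lesssim\eta_0\int_I|f|$. Since $\Re\int_If\ge\frac12\int_I|f|$, the lemma follows.
\end{proof}

\section{Identities}\label{iden}

\subsection{Self-similar variables}\label{idenss}
For $c\in\C$, the substitution
$$(F,U,K)\mapsto(F+c,\ U-\bar cR,\ K+\bar cF+\tfrac12|c|^2)$$
preserves the boundary relations in \eqref{dy}. It also preserves the expressions $UR'-U'R$ and $UF'+RK'$. Let $r,q,u,k$ be as in \eqref{N}, evaluated at $(x/t^\gamma,\tau)$ with $\tau=-\log t$. Let
\begin{equation}\label{ss}
\begin{gathered}
R=t^mr,\qquad F=t^n(q-2i),\\ U=t^{\gamma-1}(u-2ir),\qquad K=t^{2\Re n}(k+2iq+2).
\end{gathered}
\end{equation}
Take $c=-2it^n$ above, and use $m+\bar n=\gamma-1$. We find that the boundary relations hold, and that
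\begin{align*}
R_t+UR'-U'R&=t^{m-1}(\mathcal N_1-r_\tau),\\
F_t+UF'+RK'+igR&=t^{n-1}(\mathcal N_2-q_\tau+igt^{\gamma-2\Re n}r),
\end{align*}
where $\mathcal N_1,\mathcal N_2$ are the components of $\mathcal N(r,q)$.

\subsection{The linearization at the corner flow}\label{idenlin}
In the frame of the vertex the corner flow is steady, and the linearized equation is
\begin{equation}\label{B1}
\begin{gathered}
\dot R_t+3(\dot U\zeta'-\dot U'\zeta)=0,\qquad\dot F_t+\dot U\zeta'+\dot R\,(\zeta^2)'+3\zeta\dot K'=0,\\
\Im\dot U=\Im\big(\bar\zeta(3\dot F-\dot R)\big),\qquad\Re\dot K=\Re(\bar\zeta\dot F)\qquad\text{on }\R\setminus\{0\}.
\end{gathered}
\end{equation}
For $\lambda\in\C$ and $c=-2i\bar\lambda t$, one solution is
$$(\dot R,\dot F,\dot U,\dot K)=\big(-3\lambda\zeta,\ \bar\lambda\zeta+c,\ -3\bar c\zeta,\ 2(\Re\lambda)\zeta^2+\bar c\zeta\big).$$

Let $V=-\dot U/(3\zeta)$ and $\Phi=2iV-\dot K_t$. Since $\partial_x=\frac i{3\zeta^2}\partial_\zeta$, the first equation and the $t$ derivative of the second are
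$$\dot R_t=-3i\,\partial_\zeta V,\qquad\dot F_{tt}=\frac i\zeta\,(V_t+\partial_\zeta\Phi).$$
This is \eqref{VPhi}. On the real line let $\omega:=\zeta/\sigma=\pm e^{\pm i\pi/6}$. Then $\partial_\sigma=\omega\partial_\zeta$, $i\bar\zeta/\zeta=\omega$ and $2i-\omega=\sqrt3\,i\zeta/|\sigma|$. Hence
$$\bar\zeta\dot F_{tt}=\omega V_t+\Phi_\sigma,\qquad\bar\zeta\dot R_{tt}=-3\zeta V_{t\sigma},\qquad\dot K_{tt}=2iV_t-\Phi_t .$$
Differentiate the boundary relations in \eqref{B1} twice in $t$. With $\Phi=\varphi+i\psi$ we get
$$(\partial_t+\partial_\sigma)\Im(\zeta V_t)=-\psi_\sigma,\qquad(\partial_t+\partial_\sigma)\varphi=\Re\big((2i-\omega)V_t\big)=-\frac{\sqrt3}{|\sigma|}\Im(\zeta V_t).$$
These give \eqref{bern} and \eqref{scalar}.

\end{document}
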